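\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\dv}{div}

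\begin{document}

\title{Smooth limits of hypersurfaces of prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth projective limit of $n$-dimensional hypersurfaces of prime degree $p$ is again a hypersurface once $n\ge 140\log p\cdot\log(14\log p)$. This answers a question of Mori for all primes up to $\exp(n/(140\log n))$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{smooth limit of hypersurfaces} of degree $d\ge2$ and dimension $n$ is the central fiber $Y=Y_0$ of a smooth projective family $\pi\colon\cY\to\DD$ over a disk in which every other fiber $Y_t$ is isomorphic to a hypersurface of degree $d$ in $\PP^{n+1}$. Such a limit need not be a hypersurface. If $d=ak$ with $a,k\ge2$, and $f$, $g$ are general forms of degrees $a$, $d$, then the family
\[
\{\,ty=f(x),\ y^k=g(x)\,\}\subset\PP(1^{n+2},a)\times\DD
\]
specializes hypersurfaces of degree $d$ to a $k$-fold cover of the hypersurface $f=0$. This construction is due to Mori, who asked the following \cite[p.~642]{Mori}: \emph{if $n\ge3$ and the degree is a prime $p$, is every smooth limit a hypersurface?}

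The condition $n\ge3$ is necessary. There are counterexamples for quintic surfaces (Horikawa~\cite{Horikawa}), for plane quintics (Griffin~\cite{Griffin}), and for plane curves whose degree is an odd prime Markov number (DeVleming--Stapleton~\cite{DS}). For $n\ge3$ the answer is positive if $p=2$ or $p=3$, by the characterizations of quadrics and cubics (cf.~\cite{KO}, \cite{Fujita}). Ottem--Schreieder~\cite{OS} settled $p=5$ in every dimension $n\ge3$, and $p=7$ for $n=3$.

The difficulty is that the limit of the system of hyperplane sections may have base points, as it does on Horikawa's surfaces. We prove that it has none, for prime and composite degrees alike, unless the degree is almost exponentially large in the dimension. All logarithms are natural.

\begin{maintheorem}[Theorem~\ref{theorem:free} and Corollary~\ref{corollary:main}]
Let $Y$ be a smooth limit of hypersurfaces of degree $d$ and dimension $n$, where
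\begin{equation}\label{equation:range}
n\ \ge\ 140\,\log d\cdot\log(14\log d).
\end{equation}
Then the limit of the system of hyperplane sections has no base points. If $d$ is prime, then it embeds $Y$ in $\PP^{n+1}$ as a hypersurface of degree $d$.
\end{maintheorem}

Condition \eqref{equation:range} holds whenever $d\le\exp(n/(140\log n))$. For large $n$ this goes far beyond the Fano range $d\le n+1$, and almost all of the degrees covered give varieties of general type. For a given prime $p$, only $O(\log p\log\log p)$ dimensions are left. We do not settle the question in those dimensions.

One step of our proof loosely resembles an idea of Park--Park--Shin~\cite{PPS}. They find rational homology balls in a smooth surface by comparing two central fibers of one punctured family. The two models differ by flips, so a piece of the general fiber that is visible in one model must also be present in the other. We compare two models that differ by a blow-up. Blowing up at a base point exposes a piece of $Y_t$ that is close to a linear space in $\PP^{n+1}$. If this linear space is large, the piece collides with a part of $Y_t$ that is visible in the original model, which is impossible because $Y_t$ is embedded. It follows that more than $n/2$ independent limit sections are singular at every base point. We then show that so many singular sections force $d$ to be nearly exponential in $n$. The main tools for this second step are Newton--Okounkov bodies and the Pr\'ekopa--Leindler inequality.

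Section~\ref{section:limit} introduces the limit linear system. In Section~\ref{section:modification} we compare the two central fibers. Section~\ref{section:multiplicity} bounds the degree from below in terms of the number of singular sections, and Section~\ref{section:prime} combines the two results.

\section{Smooth limits and their linear systems}
\label{section:limit}

Let $\pi\colon\cY\to\DD$ be as in the introduction, with $n\ge3$.

\subsection{The limit linear system}

All fibers are diffeomorphic, so they have $b_1=0$ and $H^2(Y_t,\ZZ)\cong\ZZ$. As they are projective, $H^1(\cO_{Y_t})=H^2(\cO_{Y_t})=0$ for all $t$. Hence $\operatorname{Pic}\cY\cong H^2(\cY,\ZZ)\cong\ZZ$. The relatively ample generator $\cH$ restricts to $\cO(1)$ on $Y_t$ for $t\neq0$. We put $H=\cH|_Y$, so that $H^n=d$.

The sheaf $\pi_*\cH$ is torsion free, hence free of rank $n+2$, and $\pi_*\cH/t\,\pi_*\cH$ injects into $H^0(Y,H)$. A basis of $\pi_*\cH$ therefore embeds each $Y_t$ ($t\ne0$) in $\PP^{n+1}$ and stays linearly independent on $Y$.

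\begin{definition}
The \emph{limit linear system} is the $(n+2)$-dimensional image $L$ of $\pi_*\cH$ in $H^0(Y,H)$. For a point $q$ of the base locus $\Bs L$, we denote by
\[
V_q=\{v\in L : v \text{ vanishes to order at least $2$ at } q\}
\]
the space of \emph{singular sections} at $q$.
\end{definition}

Since $L/V_q$ injects into the cotangent space at $q$, we always have $\dim V_q\ge2$.

\subsection{Linear sections}

The degree of an $r$-dimensional subvariety $C\subset Y$ is $\deg C=H^r\cdot C$. The irreducibility of the members of $|H|$ is a basic ingredient of \cite{OS}. We need its analogue in higher codimension.

\begin{lemma}\label{lemma:regular}
Let $v_1,\dotsc,v_c\in H^0(Y,H)$ be linearly independent, with zero scheme $S$. If $c\le\lceil n/2\rceil$, then $S$ has codimension $c$. If $c<\lceil n/2\rceil$, then $S$ is integral, and every section of $H$ vanishing on $S$ is a linear combination of $v_1,\dotsc,v_c$.
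\end{lemma}

\begin{proof}
The second assertion for $c-1$ implies the first for $c$. By induction we may thus assume that $S$ has codimension $c<n/2$, and it remains to prove the second assertion.

The Lefschetz theorem for $Y_t$ gives $H^{2c}(Y,\ZZ)=\ZZ\cdot H^c$. So every subvariety of codimension $c$ has degree at least $d$. The scheme $S$ is Cohen--Macaulay of degree $d$, hence integral. Kodaira vanishing gives $H^{i-1}(Y,(1-i)H)=0$ for $2\le i\le c$, and the Koszul resolution then shows that the $v_i$ span $H^0(\mathcal{I}_S(H))$.
\end{proof}

\begin{example}\label{example:quadrics}
The lemma alone does not exclude base points. Let $Y'\subset\PP^{n+b+2}$ be a general intersection of $b+2$ quadrics containing a linear space $\PP^b$. It is smooth if $n\ge2b$, it has degree $2^{b+2}$, and the proof of Lemma~\ref{lemma:regular} applies to it. The linear forms vanishing on $\PP^b$ form an $(n+2)$-dimensional system with base locus $\PP^b$, and $\dim V_q=b+2$ at each base point.
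\end{example}

\section{Modifying the central fiber}
\label{section:modification}

We now use that the nearby fibers are embedded in $\PP^{n+1}$.

\begin{theorem}\label{theorem:collision}
At every base point $q$ of the limit linear system, $\dim V_q>\lceil n/2\rceil$.
\end{theorem}

\begin{proof}
Suppose that $j=\dim V_q\le\lceil n/2\rceil$, and put $\rho=n+2-j$. Choose a basis $u_1,\dotsc,u_\rho,v_1,\dotsc,v_j$ of $\pi_*\cH$ such that the $v_i$ restrict to a basis of $V_q$. Trivialize $\cH$ near $q$. The differentials of the $u_i|_Y$ are independent at $q$, so $\cY$ has local coordinates $(u,w,t)$ centered at $q$, with $w=(w_1,\dotsc,w_{n-\rho})$.

There are no base points for $t\ne0$. Hence the vector $v(0,0,t)$ vanishes to a finite order $k\ge1$ at $t=0$. After a constant linear change of the $v_i$,
\[
v(0,0,t)=t^k(0,\dotsc,0,1)+O(t^{k+1}).
\]
On $\PP^{n+1}$ we use the affine coordinates $U=u/v_j$ and $U'=(v_1,\dotsc,v_{j-1})/v_j$.

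We first look at the original central fiber. By Lemma~\ref{lemma:regular}, the scheme $S=\{v_1=\dots=v_{j-1}=0\}\subset Y$ is integral of codimension $j-1$, and $v_j$ does not vanish identically on it. Choose a smooth point $y\in S$ with $v_j(y)\ne0$. Then $y\neq q$, the maps $U$ and $U'$ are holomorphic on $\cY$ near $y$, and $U'|_Y$ is a submersion at $y$ with $U'(y)=0$.

Next we blow up the ideal $(u,w,t^k)$, which is supported at $q$ and so leaves the other fibers unchanged. We need only the following slice of one chart:
\[
\alpha(\xi,t)=(t^k\xi,0,t)\in\cY,\qquad (\xi,t)\in\CC^\rho\times\DD \text{ near } (U(y),0).
\]
Since $\partial v/\partial u$ vanishes at $q$, we have $v(t^k\xi,0,t)=v(0,0,t)+O(t^{k+1})$. Therefore $(U,U')\circ\alpha$ extends holomorphically across $t=0$, where its value is $(\xi,0)$. By the inverse function theorem, the image of this slice in $\PP^{n+1}\times\DD$ is a graph
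\[
U'=G(U,t),
\]
where $G$ is holomorphic near $(U(y),0)$ and $G(U,0)=0$.

Consider the equation $U'-G(U,t)=0$ on $\cY$ near $y$. On $Y$ it reduces to $U'=0$. The implicit function theorem thus gives solutions $y_t\in Y_t$ with $y_t\to y$ as $t\to0$. For small $t\neq 0$, the point $y_t$ has the same image in $\PP^{n+1}$ as a point $\alpha(\xi_t,t)\in Y_t$ with $\xi_t$ bounded. The latter points tend to $q\ne y$. So $Y_t\to\PP^{n+1}$ is not injective, a contradiction.
\end{proof}

\section{Multiplicities in a base locus}
\label{section:multiplicity}

No degeneration is involved in this section. Let $Y$ be any smooth projective variety of dimension $n$, let $H$ be an ample line bundle with $H^n=d\ge2$, and let $L\subset H^0(Y,H)$ be an $(n+2)$-dimensional subspace with $\Bs L\ne\emptyset$. We define $V_q$ as before.

\begin{theorem}\label{theorem:degree}
Let $s$ be a positive integer with the following properties:
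\begin{enumerate}
\item for $c\le s$, any $c$ linearly independent elements of $L$ have common zero locus of codimension $c$;
\item $\dim V_q\ge s$ for every $q\in\Bs L$.
\end{enumerate}
Then $s<5\lambda\log\lambda$, where $\lambda=14\log d$.
\end{theorem}

If $H$ were very ample, then intersecting $s$ singular sections would give $d\ge2^s$ at once. For an ample $H$ we must first bound the multiplicities of subvarieties of $\Bs L$ in terms of their degrees. We fix an irreducible component $B$ of $\Bs L$ and put $b=\dim B$.

\subsection{A fibration attached to the base locus}
\label{subsection:fibration}

Let $\Gamma\subset Y\times\PP^{n+1}$ be the closure of the graph of the map defined by $L$. We regard the elements of $L$ also as linear forms on $\PP^{n+1}$. For $q\in\Bs L$, let $\Lambda_q\subset\PP^{n+1}$ be the linear subspace, possibly empty, on which $V_q$ vanishes.

\begin{lemma}\label{lemma:cone}
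If $q\in\Bs L$ and $(q,\omega)\in\Gamma$, then the fiber of $\Gamma$ over $q$ contains the linear span of $\omega$ and $\Lambda_q$.
\end{lemma}

\begin{proof}
Choose a basis $(u,v)$ of $L$ such that $v$ is a basis of $V_q$, and local coordinates $(u,w)$ centered at $q$. There is an arc through $q$ along which $(u,v)=\tau^k\widehat\omega+O(\tau^{k+1})$, where $k\ge1$ and $\widehat\omega$ represents $\omega$. Add $\tau^k\xi$ to the $u$-coordinates of the arc. This changes $v$ by $O(\tau^{k+1})$, so it replaces $\widehat\omega$ by $\widehat\omega+(\xi,0)$. The vector $\xi$ is arbitrary.
\end{proof}

Let $M$ be the pullback of $\cO(1)$ to $\Gamma$. Then $H-M$ is represented by an effective Cartier divisor $D$ whose support is the preimage of $\Bs L$. Choose a component $E$ of $D$ that maps onto $B$. As $H$ and $M$ are nef,
\begin{equation}\label{equation:E}
\sum_{i=0}^{n-1}M^iH^{n-1-i}\cdot E\ \le\ \sum_{i=0}^{n-1}M^iH^{n-1-i}(H-M)\ =\ H^n-M^n\ \le\ d .
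\end{equation}
Let $W\subset\PP^{n+1}$ be the image of $E$, and let
\[
\varphi=n-1-\dim W
\]
be the dimension of a general fiber of $E\to W$.

The fibers of $E\to B$ are closed subsets of $\PP^{n+1}$ of dimension at least $n-1-b$. So the intersection of $E$ with $n-1-b$ general hyperplanes of $\PP^{n+1}$ has a $b$-dimensional component $\widetilde B$ that maps onto $B$. By generality, a general point of $\widetilde B$ lies on no other component of $D$ and maps to a smooth point of $W$. The image of $\widetilde B$ in $W$ has dimension $l=b-\varphi$. From \eqref{equation:E} we get
\begin{equation}\label{equation:mixed}
\sum_{i=0}^{b}M^iH^{b-i}\cdot\widetilde B\ \le\ d .
\end{equation}

Choose $x_0,\dotsc,x_l\in L$ such that the functions $z_i=x_i/x_0$ ($1\le i\le l$) are algebraically independent on $\widetilde B$. Complete them to a transcendence basis $z_1,\dotsc,z_l,\zeta_1,\dotsc,\zeta_\varphi$ of $\CC(\widetilde B)$. Let $(q,\omega)\in\widetilde B$ be a very general point. At this point $\widetilde B$ is smooth, and both $\widetilde B\to B$ and $(z,\zeta)$ are \'etale. Near $q$, the variety $B$ is smooth and equals $\Bs L$ as a set. After subtracting constants from $z$ and $\zeta$, we may identify
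\[
\widehat\cO_{B,q}=\widehat\cO_{\widetilde B,(q,\omega)}=\CC[[z,\zeta]].
\]

Let $\Phi\times\{\omega\}$ be the component through $(q,\omega)$ of the fiber of $\widetilde B$ over $\omega$. Then $\Phi\subset B$ has dimension $\varphi$, and its ideal in $\CC[[z,\zeta]]$ is $(z)$. Moving $q$ along $\Phi$, we may assume that $q$ is also a very general point of $\Phi$.

\begin{lemma}\label{lemma:Phi}
At least $\varphi+2$ linearly independent elements of $L$ vanish to order at least $2$ along $\Phi$.
\end{lemma}

\begin{proof}
Let $q'\in\Phi$ be general. Since $E$ is the only component of $D$ through $(q',\omega)$, Lemma~\ref{lemma:cone} shows that $W$ contains the span of $\omega$ and $\Lambda_{q'}$. Hence $\Lambda_{q'}$ lies in the embedded tangent space of $W$ at $\omega$. The linear forms vanishing on this tangent space therefore belong to $V_{q'}$. They form a space of dimension $n+1-\dim W=\varphi+2$ which does not depend on $q'$.
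\end{proof}

\subsection{Convex bodies}

In this subsection we assume $b\ge1$. We use the construction of Newton--Okounkov bodies (cf.~\cite{LM}, \cite{KK}) and prove the properties that we need.

Order the exponents $(\gamma',\gamma'')\in\NN^l\times\NN^\varphi=\NN^b$ of the monomials $z^{\gamma'}\zeta^{\gamma''}$ by comparing the tuples $(|\gamma'|,\gamma',|\gamma''|,\gamma'')$ lexicographically. This is a well-ordering compatible with addition. The \emph{leading exponent} of a nonzero power series is the smallest exponent occurring in it. It defines a valuation.

Let $A_m\subset\NN^b$ be the set of leading exponents of nonzero elements of $H^0(B,mH)$. Then $\#A_m=h^0(B,mH)$ and $A_m+A_{m'}\subset A_{m+m'}$. So the closure $\Delta\subset\RR^b$ of $\bigcup_m A_m/m$ is convex. The valuation has value group $\ZZ^b$ on $\CC(\widetilde B)$, which is finite over $\CC(B)$. Hence the sets $A_m$ span $\RR^b$. Since $0\in\Delta$, the interior of $\Delta$ is nonempty.

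We call a subset of $\NN^b$ a \emph{lower set} if with each element it contains all elements that are coordinatewise smaller. A \emph{ray of type $J$}, for $J\subset\{1,\dotsc,b\}$, is a set $\gamma+\NN^J$ with $\gamma_i=0$ for $i\in J$. Its \emph{dimension} is $|J|$. We write $\pr_J\colon\RR^b\to\RR^J$ for the coordinate projection.

The next lemma is the familiar device of differentiating at a very general point; compare \cite{EKL} and \cite{FL}.

\begin{lemma}\label{lemma:lower}
Each $A_m$ is a lower set.
\end{lemma}

\begin{proof}
Using a rational trivialization of $H$, write a basis of $H^0(B,mH)$ as a vector $f$ with entries in $\CC(\widetilde B)$. Take derivatives with respect to $(z,\zeta)$. Then $\gamma\notin A_m$ if and only if the value of $\partial^\gamma f$ at $(q,\omega)$ is a linear combination of the values of the $\partial^\delta f$ with $\delta<\gamma$. As the point is very general, this holds if and only if $\partial^\gamma f$ is such a combination over $\CC(\widetilde B)$. Differentiating that relation with respect to the $i$-th variable shows that $\gamma+e_i\notin A_m$.
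\end{proof}

\begin{lemma}\label{lemma:count}
Let $A'_m\subset\NN^b$ be finite lower sets, nonempty for $m\gg0$, with $A'_m+A'_{m'}\subset A'_{m+m'}$. Suppose that the closure $\Delta'$ of $\bigcup_m A'_m/m$ has nonempty interior. Then for every ray $R$ of type $J$,
\[
\liminf_{m\to\infty}\ m^{-|J|}\,\#(A'_m\cap R)\ \ge\ \vol(\pr_J\Delta').
\]
\end{lemma}

\begin{proof}
Write $R=\gamma+\NN^J$, and let $a$ be an interior point of $\pr_J\Delta'$. There are $m_0$ and $g\in A'_{m_0}$ such that all coordinates of $g$ are positive and $a_i<g_i/m_0$ for $i\in J$. For a suitable constant $c$ and all large $m$, the set $A'_m$ contains $(\lfloor m/m_0\rfloor-c)g$. So $a$ has a neighborhood $Q$ such that $\gamma+(mQ\cap\NN^J)\subset A'_m$ for $m\gg0$. The same then holds for every compact subset $Q$ of the interior of $\pr_J\Delta'$.
\end{proof}

Taking $R=\NN^b$, we see that $\Delta$ has finite volume and is therefore bounded. The inclusion $A_m\subset m\Delta$ now gives
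\begin{equation}\label{equation:Delta}
b!\vol\Delta\ \ge\ \deg B\ \ge\ 1 .
\end{equation}
Let $\Sigma\subset\RR^l\times\{0\}$ be the simplex with vertices $0,e_1,\dotsc,e_l$, and let $K$ be the convex hull of $\Delta\cup\Sigma$.

\begin{lemma}\label{lemma:K}
We have $b!\vol K\le d$.
\end{lemma}

\begin{proof}
Fix positive integers $k$ and $k'$. The sets $A'_m=A_{km}+(k'm\Sigma\cap\NN^b)$ satisfy the assumptions of Lemma~\ref{lemma:count}. Their elements are leading exponents of sections of $m(kH+k'M)$ on $\widetilde B$, because $1,z_1,\dotsc,z_l$ are sections of $M$ in the trivialization given by $x_0$. As $kH+k'M$ is ample, we obtain
\[
b!\vol(k\Delta+k'\Sigma)\le(kH+k'M)^b\cdot\widetilde B.
\]
By homogeneity and continuity this holds for all real $k,k'\ge0$. With \eqref{equation:mixed} it gives
\[
\int_0^1\vol\bigl((1-\tau)\Delta+\tau\Sigma\bigr)\,d\tau\ \le\ \frac1{(b+1)!}\sum_{i=0}^bM^iH^{b-i}\cdot\widetilde B\ \le\ \frac{d}{(b+1)!}.
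\]
The left side equals $\int_K\ell$, where $\ell(a)$ is the length of $\{\tau\in[0,1]: a\in(1-\tau)\Delta+\tau\Sigma\}$. The function $\ell$ is concave and nonnegative on $K$, and $\ell(0)=1$. So $\ell\ge h$ on $(1-h)K$ for $0\le h\le1$, whence $\int_K\ell\ge\vol K/(b+1)$.
\end{proof}

We use the convention $0^0=1$. For $J\subset\{1,\dotsc,b\}$, put $\kappa_J=1$ if $J$ contains the indices of all the $\zeta_i$, and $\kappa_J=\varphi^{\varphi}$ otherwise.

\begin{lemma}\label{lemma:prK}
We have $|J|!\vol(\pr_JK)\ge1/\kappa_J$.
\end{lemma}

\begin{proof}
This is clear if $\varphi=0$, so let $\varphi\ge1$. Put $F=\Delta\cap(\{0\}\times\RR^\varphi)$. For $m\gg0$ every section of $mH$ on $\Phi$ extends to $B$. By our choice of order, a nonzero section and its extension have the same leading exponent. Hence $\varphi!\vol F\ge\deg\Phi\ge1$.

By Ein--K\"uchle--Lazarsfeld~\cite{EKL}, an ample line bundle on an irreducible projective variety of dimension $\varphi$ has Seshadri constant at least $1/\varphi$ at a very general point. Thus for every $0<\varepsilon<1/\varphi$ and $m\gg0$, the sections of $mH|_\Phi$ generate $\lfloor\varepsilon m\rfloor$-jets at $q$; see \cite[Theorem~5.1.17]{Lazarsfeld}. So $F$ contains the standard simplex of $\RR^\varphi$ scaled by $1/\varphi$.

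Now $\pr_JK$ contains the convex hull of $\Sigma\cap\RR^J$ and $F\cap\RR^J$. These two bodies lie in complementary coordinate subspaces of $\RR^J$. If the second subspace has dimension $r'$, then $|J|!$ times the volume of the hull equals $r'!\vol(F\cap\RR^J)$. This number is at least $1$ if $r'=\varphi$, and it is always at least $\varphi^{-r'}$.
\end{proof}

We transfer this bound from $K$ to $\Delta$. It is essential that the loss is exponential only in the codimension $b-|J|$.

\begin{proposition}\label{proposition:projection}
If $|J|=b-i$, then $|J|!\vol(\pr_J\Delta)\ge 1/(4^id^2\kappa_J)$.
\end{proposition}

\begin{proof}
The cases $i=0$ and $i=b$ are immediate. Otherwise, let $f(a)$ and $h(a)$ be the $i$-dimensional volumes of the fibers of $\Delta$ and $K$ over $a\in\RR^J$. If $a'\in\pr_JK$, then the fiber of $K$ over $(a+a')/2$ contains a half-size translate of the fiber of $\Delta$ over $a$. So $h((a+a')/2)\ge2^{-i}f(a)$.

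The Pr\'ekopa--Leindler inequality (see \cite{Gardner}) states that nonnegative integrable functions with $h((a+a')/2)^2\ge g_1(a)g_2(a')$ for all $a,a'$ satisfy $(\int h)^2\ge\int g_1\int g_2$. Take $g_1=4^{-i}f^2$, and let $g_2$ be the indicator function of $\pr_JK$. Together with the Cauchy--Schwarz inequality this yields
\[
(\vol K)^2\ \ge\ 4^{-i}\vol(\pr_JK)\int f^2\ \ge\ 4^{-i}\vol(\pr_JK)\,\frac{(\vol\Delta)^2}{\vol(\pr_J\Delta)} .
\]
By \eqref{equation:Delta} and Lemma~\ref{lemma:K} we have $\vol K\le d\vol\Delta$. Now apply Lemma~\ref{lemma:prK}.
\end{proof}

\subsection{Multiplicity and degree}

Let $T$ be either $\Phi$ or the point $q$. Put $\kappa_T=1$ in the first case and $\kappa_T=\varphi^\varphi$ in the second.

\begin{proposition}\label{proposition:multiplicity}
If $C\subset B$ is a subvariety of codimension $i$ containing $T$, then
\[
\mult_TC\ \le\ 4^i\,d^2\,\kappa_T\deg C .
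\]
\end{proposition}

\begin{proof}
We may assume that $r=\dim C\ge1$. Let $I\subset\CC[[z,\zeta]]$ be the ideal of $C$. Let $N\subset\NN^b$ be the lower set of all exponents that are not leading exponents of elements of $I$. Sections with distinct leading exponents in $N$ stay linearly independent on $C$, so
\begin{equation}\label{equation:sections}
h^0(C,mH)\ \ge\ \#(A_m\cap N).
\end{equation}
By Lemma~\ref{lemma:count}, $N$ therefore contains no ray of dimension greater than $r$.

We claim that $N$ contains at least $\mult_TC$ rays of dimension $r$ whose types satisfy $\kappa_J\le\kappa_T$. Recall the standard count for a monomial ideal: a lower set with $\mu$ rays of dimension $r$ and none of higher dimension has $\mu k^r/r!+O(k^{r-1})$ elements of degree less than $k$.

Suppose that $T=q$, and let $\fm=(z,\zeta)$. A monomial of degree less than $k$ with exponent outside $N$ is congruent modulo $I+\fm^k$ to a combination of larger monomials of degree less than $k$. So the monomials of degree less than $k$ with exponents in $N$ span $\CC[[z,\zeta]]/(I+\fm^k)$. This space has dimension $\mult_qC\cdot k^r/r!+O(k^{r-1})$, and the claim follows.

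Suppose that $T=\Phi$, and put $N'=\{\gamma'\in\NN^l:\{\gamma'\}\times\NN^\varphi\subset N\}$. Let $I_k$ be the $\CC[[\zeta]]$-module formed by the parts of $z$-degree $k$ of the elements of $I\cap(z)^k$. An exponent $\gamma'$ of degree $k$ lies outside $N'$ exactly when $z^{\gamma'}$ is the first $z$-monomial of some element of $I_k$. The number of such exponents is the rank of $I_k$. So the number of elements of $N'$ of degree $k$ is the rank of $\bigl((z)^k+I\bigr)/\bigl((z)^{k+1}+I\bigr)$ over $\CC[[\zeta]]$. This rank is the value at $k$ of the Hilbert function of the local ring $\cO_{C,\Phi}$. Hence $N'$ contains $\mult_\Phi C$ rays of dimension $r-\varphi$. Their products with $\NN^\varphi$ are the required rays.

Two distinct rays of dimension $r$ have $O(m^{r-1})$ common points in $m\Delta$. By \eqref{equation:sections}, Lemma~\ref{lemma:count} and Proposition~\ref{proposition:projection}, each of our rays therefore contributes at least $1/(4^id^2\kappa_T)$ to $\deg C=\lim r!\,h^0(C,mH)/m^r$.
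\end{proof}

\subsection{Intersecting singular sections}

We now raise the ratio of multiplicity to degree by successive intersections, in the manner of Pukhlikov~\cite{Pukhlikov}. As in the St\"uckrad--Vogel algorithm \cite{FOV}, components that fall into the base locus are set aside. The multiplicity is weighted so as to absorb the factor $4^i$.

\begin{proposition}\label{proposition:bezout}
Assume condition \textup{(1)} of Theorem~\ref{theorem:degree}. If $\sigma\le s$ linearly independent sections $v_1,\dotsc,v_\sigma\in L$ vanish to order at least $2$ along $T$, then
\[
(5/4)^\sigma\le d^3\kappa_T .
\]
\end{proposition}

\begin{proof}
Let $\fm$ be the maximal ideal of $\cO_{Y,T}$ and let $I_B$ be the ideal of $B$. Since $B$ is smooth at the generic point of $T$, the ideal $I_B$ is generated by part of a regular system of parameters. Put
\[
\fa=I_B+\fm^4,\qquad b'=b-\dim T.
\]
For a subvariety $S\subset Y$, let $e(S)$ be the Samuel multiplicity of $\fa$ in $\cO_{S,T}$ if $S\supset T$, and let $e(S)=0$ otherwise. Extend $e$ linearly to cycles. Then $e(Y)=4^{b'}$. If $T\subset C\subset B$ and $C$ has codimension $i(C)$ in $B$, then $e(C)=4^{b'-i(C)}\mult_TC$.

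We use the standard inequality
\begin{equation}\label{equation:samuel}
e\bigl(\dv(g|_S)\bigr)\ \ge\ k\,e(S)\qquad\text{for } g\in\fa^k \text{ with } g|_S\ne0;
\end{equation}
see \cite[Theorems~14.7 and~14.9]{Matsumura}. Each $v_j$ lies in $I_B\cap\fm^2=I_B\fm$, so $v_j^4\in\fa^5$. By condition (1) the successive intersections with $v_1,\dotsc,v_\sigma$ are proper. By \eqref{equation:samuel} they produce an effective cycle of degree $d$ with $e\ge(5/4)^\sigma4^{b'}$.

Discard the components that do not contain $T$. If a remaining component $S$ is not contained in $\Bs L$, replace it by $\dv(v|_S)$ for some $v\in L$ with $v|_S\ne0$. This preserves the degree, and it does not decrease $e$ because $v\in\fa$. Repeat these two steps. The process stops because dimensions drop.

As $B$ is the only component of $\Bs L$ containing $T$, we end with an effective cycle $\sum a_CC$, where $T\subset C\subset B$, such that
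\[
\sum a_C\deg C\le d,\qquad \sum a_C\,4^{-i(C)}\mult_TC\ \ge\ (5/4)^\sigma .
\]
By Proposition~\ref{proposition:multiplicity}, the second sum is at most $d^2\kappa_T$ times the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:degree}]
Suppose that $s\ge5\lambda\log\lambda$. Since $d\ge2$, we have $\log\lambda>2$, and so $s>\lambda$. Note also that $1/\log(5/4)<4.5$.

First take $T=\Phi$. By Lemma~\ref{lemma:Phi}, Proposition~\ref{proposition:bezout} applies with $\sigma=\min(\varphi+2,s)$. It gives $\sigma<13.5\log d<\lambda$. Hence $\varphi<\lambda$.

Next take $T=q$. By condition (2), Proposition~\ref{proposition:bezout} applies with $\sigma=s$. It gives $(5/4)^s\le d^3\varphi^\varphi\le d^3\lambda^\lambda$. Therefore
\[
s<\lambda+4.5\,\lambda\log\lambda<5\lambda\log\lambda,
\]
a contradiction.
\end{proof}

\begin{example}[Continued from Example~\ref{example:quadrics}]
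If $b+2\le\lceil n/2\rceil$, then the system on $Y'$ satisfies both conditions of Theorem~\ref{theorem:degree} with $s=b+2=\log_2d$. So the bound in that theorem is optimal up to a factor $O(\log\log d)$.
\end{example}

\section{Smooth limits of prime degree}
\label{section:prime}

We return to a smooth limit $Y$ of hypersurfaces of degree $d$ and dimension $n$, with limit linear system $L$.

\begin{theorem}\label{theorem:free}
If $n\ge140\log d\cdot\log(14\log d)$, then $L$ has no base points. It defines a finite morphism of degree $d/a$ from $Y$ onto a hypersurface $Z\subset\PP^{n+1}$ of some degree $a\ge2$.
\end{theorem}

\begin{proof}
Suppose that $\Bs L\ne\emptyset$. By Lemma~\ref{lemma:regular} and Theorem~\ref{theorem:collision}, both conditions of Theorem~\ref{theorem:degree} hold with $s=\lceil n/2\rceil$. Hence
\[
n\le2s<10\lambda\log\lambda=140\log d\cdot\log(14\log d),
\]
contrary to the assumption.

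So $L$ defines a morphism $\psi\colon Y\to\PP^{n+1}$, which is finite because $H$ is ample. Its image $Z$ is not a hyperplane, since $\dim L=n+2$. Finally, $\deg\psi\cdot\deg Z=H^n=d$.
\end{proof}

\begin{corollary}\label{corollary:main}
Let $p$ be a prime and let $n\ge140\log p\cdot\log(14\log p)$. Then every smooth limit of hypersurfaces of degree $p$ and dimension $n$ is a hypersurface of degree $p$ in $\PP^{n+1}$.
\end{corollary}

\begin{proof}
In Theorem~\ref{theorem:free} we must have $a=p$. So $Z$ has the same Hilbert polynomial as the hypersurfaces $Y_t$, and by flatness this is the Hilbert polynomial of $(Y,H)$. The cokernel of the inclusion $\cO_Z\subset\psi_*\cO_Y$ thus has Hilbert polynomial zero, so it vanishes. Since $\psi$ is finite, it is an isomorphism onto $Z$.
\end{proof}

\begin{remark}
The constant in \eqref{equation:range} has not been optimized. Both its size and the factor $\log(14\log d)$ come from base loci of positive dimension. If $L$ has an isolated base point $q$, take $B=T=\{q\}$ in the proof of Proposition~\ref{proposition:bezout}. Then $\fa=\fm$ and $v_j\in\fa^2$, so the same argument gives $d\ge2^{\lceil n/2\rceil}$ for every $n\ge3$.
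\end{remark}

\end{document}
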